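\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the Cantor spectrum of magnetic lattice operators\\ with arbitrary finite range}
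\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Azbel and Hofstadter predicted that a two-dimensional Bloch band becomes a Cantor set in an irrational magnetic field. We prove this for every one-band tight-binding model of finite range whose symbol depends on both variables, and for all values of the flux outside a countable set. If the model is invariant by a rotation of order 3, 4 or 6, the spectrum has moreover zero Lebesgue measure, again outside a countable set of fluxes. The hopping amplitudes are subject to no smallness or genericity condition. For lattices with several points per cell, such as the kagome lattice, we obtain zero measure for almost every flux when the model has such a symmetry, its amplitudes are algebraic numbers and one of its complex Fermi curves without field is non degenerate. The proofs combine an exact identity between resolvents, Gevrey regularity in the flux, and algebraic elimination at rational fluxes.
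\end{abstract}

\section{Introduction}

The object of this article is the tight-binding operator in a constant magnetic field
\begin{equation}\label{defH}
(H_\g u)(x)=\sum_{x'\in\Gamma}t(x,x')\,e^{-i\frac\g2 x\wedge x'}\,u(x'),\qquad u\in\ell^2(\Gamma).
\end{equation}
Points are written in a basis of the lattice of periods. Thus $\Gamma=\{b_1,\dots,b_n\}+\Z^2$, where the $b_i\in\Q^2$ are distinct modulo $\Z^2$, $x\wedge x'=x_1x_2'-x_2x_1'$, and $\g\in\R$ is the flux per cell. The amplitudes satisfy $t(x',x)=\overline{t(x,x')}$ and $t(x+k,x'+k)=t(x,x')$ for $k\in\Z^2$, and they vanish when $|x-x'|$ is large. We call the flux rational or irrational according to the nature of $\g/2\pi$.

Such operators give the leading part of the low lying spectrum of a periodic magnetic Schr\"odinger operator in the semi-classical limit. This was proved by Helffer and Sj\"ostrand \cite{HS88} for the square lattice, by Kerdelhu\'e \cite{Ker92} for the triangular and hexagonal lattices, and by Kerdelhu\'e and Royo-Letelier \cite{KR14} for the kagome lattice. The question behind these reductions goes back to Azbel \cite{Azb64} and Hofstadter \cite{Hof76}: is the spectrum a Cantor set when the flux is irrational, and is its measure zero? It has been answered for a few models of very short range and for certain classes of second order difference operators (see Section \ref{review}). Here we treat arbitrary finite range.

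We begin with one point per cell: $\Gamma=\Z^2$ and $t(x,x')=a_{x-x'}$. By \cite[Theorem 2.1]{KR14}, for $\g\ne0$ the spectrum of $H_\g$ is that of the Weyl quantization ${\rm Op}^W_\g a$ of the real trigonometric polynomial
\[
a(x,\xi)=\sum_k a_k\,e^{i(k_1x+k_2\xi)} .
\]
If $a$ is a function of a single linear form, the spectrum is the range of $a$ for every $\g$. We exclude this case and no other.

\begin{hypothesis}\label{hyp2d}
$\Gamma=\Z^2$, and the vectors $k$ such that $a_k\neq0$ span $\R^2$.
\end{hypothesis}

\begin{theorem}\label{thCantor}
Under Hypothesis \ref{hyp2d}, the spectrum of $H_\g$ is a Cantor set for all $\g\in\R$ outside a countable set.
\end{theorem}

This Cantor set may have positive measure, as for $\cos\xi+\lambda\cos x$ with $\lambda>1$. Our second result says that the symmetry of the crystal is enough to prevent this.

\begin{hypothesis}\label{hyprot}
There is $\kappa\in SL_2(\Z)$ of order $3$, $4$ or $6$ such that $\kappa\Gamma=\Gamma$ and $t(\kappa x,\kappa x')=t(x,x')$ for all $x,x'\in\Gamma$.
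\end{hypothesis}

\begin{theorem}\label{thzero}
Assume that $\Gamma=\Z^2$, that $a$ is not constant and that Hypothesis \ref{hyprot} holds. Then, for all $\g\in\R$ outside a countable set, the spectrum of $H_\g$ is a Cantor set of zero Lebesgue measure, and it is purely singular continuous.
\end{theorem}

With several points per cell, symmetry alone is not sufficient. In the kagome lattice, join each point with amplitude $1$ to the two points opposite to it across a hexagon. The model has all the symmetries of the lattice, but it is a direct sum of straight chains, and its spectrum is $[-2,2]$ for all $\g$. We therefore need a further condition, and we give one which involves only the operator without field. Put
\[
P^0(\zeta,E)=\det\Big(E\,\delta_{ij}-\sum_k t(b_i+k,b_j)\,\zeta^k\Big)_{1\le i,j\le n},\qquad \zeta\in(\C^*)^2 .
\]
The zero set of $P^0(\cdot,E)$ is the complex Fermi curve at energy $E$. Let $A_{ij}$ be the set of $k$ such that $t(b_i+k,b_j)\ne0$, with $0$ added when $i=j$. Let $\cN$ be the convex hull of the sets $A_{1\pi(1)}+\dots+A_{n\pi(n)}$, where $\pi$ runs over the permutations. This polygon contains the exponents of $P^0$.

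\begin{hypothesis}\label{hypFermi}
\begin{itemize}
\item[A.] The amplitudes $t(x,x')$ are algebraic numbers.
\item[B.] The polygon $\cN$ has non empty interior, and $P^0(\cdot,E_0)$ is non degenerate for some $E_0\in\C$. This means that, for each face of $\cN$ (a vertex, an edge or $\cN$ itself), the sum of the terms of $P^0(\cdot,E_0)$ with exponent in this face has no common zero in $(\C^*)^2$ with its gradient.
\end{itemize}
\end{hypothesis}

\begin{theorem}\label{thmulti}
Under Hypotheses \ref{hyprot} and \ref{hypFermi}, the spectrum of $H_\g$ has zero Lebesgue measure for almost every $\g\in\R$.
\end{theorem}

Condition B can be decided by a finite computation. We check it in Proposition \ref{propkag} for the kagome lattice with first and second neighbours.

\begin{remark}
In Theorems \ref{thCantor} and \ref{thzero} an infinite exceptional set cannot be avoided, since the spectrum is a union of intervals at every rational flux. We do not know whether this set can contain an irrational flux. We also do not know whether Condition A is needed in Theorem \ref{thmulti}. The finite range is used in an essential way, so the infinite range remainders which occur in the reduction of the Schr\"odinger operator are not covered.
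\end{remark}

The proofs have three steps. First, a spectrum which is too thick forces an exact identity between traces, valid on a whole interval of energies. Second, these traces are Gevrey functions of the flux, because a closed path of length $j$ encloses an area $O(j^2)$. If the identity holds for uncountably many fluxes, it holds to infinite order at some irrational $\g_0$. At a rational flux $2\pi p/q=\g_0+O(q^{-2})$ it then holds up to an error $O(e^{-cq^{4/3}})$. Third, the characteristic polynomial at this rational flux has bounded degree in the Floquet multipliers. Elimination therefore costs only factors $e^{O(q)}$, and shows that the error cannot be so small.

\paragraph{Outline of the article}
\begin{itemize}
\item Section \ref{review} recalls what is known for particular lattices, and treats an example on the kagome lattice.
\item Section \ref{complex} studies the complex translations of the symbol and defines the critical energies.
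\item Section \ref{identities} contains the two identities, and Section \ref{flux} transfers them to neighbouring fluxes.
\item Section \ref{rational} expresses the first identity in terms of the characteristic polynomial at a rational flux.
\item Theorems \ref{thCantor} and \ref{thzero} are proved in Section \ref{scalar}, and Theorem \ref{thmulti} in Section \ref{multi}.
\end{itemize}

The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{Particular lattices and earlier results}\label{review}

\subsection{The square and triangular lattices}

For Harper's symbol $\cos x+\cos\xi$, the spectrum has zero measure at every irrational flux, by results of Last \cite{Las94} and of Avila and Krikorian \cite{AK06}. For $\cos\xi+\lambda\cos x$ with $\lambda\ne0$ it is a Cantor set. This is the Ten Martini problem, whose solution was completed by Avila and Jitomirskaya \cite{AJ09}. The renormalization method of Helffer and Sj\"ostrand \cite{HS88,HS89} also reaches symmetric perturbations of Harper's operator, but requires all partial quotients of $\g/2\pi$ to be large.

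The extended Harper model adds the diagonal neighbours, and includes the triangular lattice. Avila, Jitomirskaya and Marx \cite{AJM17} determined its spectral type. Their results show for which couplings the measure is zero, and Becker, Jitomirskaya and Krasovsky \cite{BJK26} proved that the Hausdorff dimension is then at most $1/2$. These results hold at all irrational fluxes, so for these particular symbols they say more than Theorem \ref{thzero}. They rest on explicit formulas and on a reduction to Jacobi matrices, which are not available for longer range.

\subsection{Quasi-periodic Schr\"odinger operators}

The symbols $2\cos\xi+v(x)$ correspond to discrete Schr\"odinger operators on $\Z$. For analytic $v$, Goldstein and Schlag \cite{GS11} proved the Cantor structure for almost every frequency in the region where the Lyapunov exponent is positive. Ge, Jitomirskaya and You proved it for all irrational frequencies, for their class of Type I operators \cite{GJY26a} and in the whole region of positive exponent \cite{GJY26b}. As reported in \cite{GJY26b}, Argentieri and Avila have announced small analytic potentials whose spectrum contains intervals.

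For a non constant trigonometric polynomial $v$, Theorem \ref{thCantor} applies to the whole spectrum, with no condition on the Lyapunov exponent or on the acceleration, at the price of countably many frequencies. For a general polynomial in two variables, we know of no earlier proof of the Cantor structure, even for almost every flux.

\subsection{The hexagonal and kagome lattices}

For the hexagonal lattice with nearest neighbours, Becker, Han and Jitomirskaya \cite{BHJ19} proved that the spectrum has zero measure at all irrational fluxes. For the kagome model of \cite{KR14}, Helffer, Kerdelhu\'e and Royo-Letelier \cite{HKR16} found an analogue of Chambers's formula. For these two models $\cN$ is a hexagon whose only interior lattice point is $0$. This simple structure is lost in the following example.

\begin{proposition}\label{propkag}
On the kagome lattice, let the amplitude be $1$ between nearest neighbours and $\epsilon$ between second neighbours. For all real algebraic $\epsilon$ outside a finite set, the spectrum of $H_\g$ has zero measure for almost every $\g$.
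\end{proposition}

\begin{proof}
We check Condition B. With quasi-momenta $\theta_1+\theta_2+\theta_3=0$ along the three directions of the bonds, and $\zeta_i=e^{2i\theta_i}$,
\[
P^0=E^3-E(m_1^2+m_2^2+m_3^2)-2m_1m_2m_3,\qquad m_i=2\cos\theta_i+2\epsilon\cos(\theta_j-\theta_l),
\]
where $\{i,j,l\}=\{1,2,3\}$. Let $\cN_0$ be the hexagon formed by the exponents of the $e^{\pm2i\theta_i}$. Then $\cN=2\cN_0$ for $\epsilon\neq0$. The coefficient of $-P^0$ is $-E^3+6E+4+O(\epsilon)$ at the origin, $E+2+O(\epsilon)$ at the vertices of $\cN_0$, $2\epsilon+O(\epsilon^2)$ at the midpoints of the edges of $\cN$, and $2\epsilon^2$ at the vertices of $\cN$.

These orders in $\epsilon$ define a subdivision of $\cN$ into $\cN_0$, six unit triangles and six unit parallelograms. The leading polynomials on the cells are non degenerate for all but finitely many $E$; on a parallelogram the condition is $2(E+2)\notin\{0,4\}$. Now degeneracy is the vanishing of the principal $A$-determinant, and the leading coefficient in $\epsilon$ of this determinant is, up to a non zero factor, the product of those of the cells \cite[Chapter 10]{GKZ94}. Hence, for a suitable $E_0$, degeneracy occurs for only finitely many $\epsilon$. Theorem \ref{thmulti} gives the result.
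\end{proof}

\section{Complex translations of the symbol}\label{complex}

This section is a version in two variables of the complexification in Avila's global theory \cite{Avi15,AJS14}. At rational flux it reduces to the theory of the Ronkin function \cite{FPT00}.

\subsection{Traces and determinants}

For $k\in\Z^2$ let $(W_ku)(\alpha)=e^{-i\frac\g2k\wedge\alpha}u(\alpha-k)$ on $\ell^2(\Z^2;\C^n)$, so that $W_kW_l=e^{-i\frac\g2k\wedge l}W_{k+l}$. A \emph{polynomial operator} is a finite sum $B=\sum B_kW_k$ with $B_k\in M_n(\C)$. The change of gauge $u(\alpha+b_i)=e^{i\frac\g2\alpha\wedge b_i}u_i(\alpha)$ transforms $H_\g$ into
\begin{equation}\label{Hpol}
H=\sum_ka_k(\g)W_k,\qquad a_k^{ij}(\g)=t(b_i+k,b_j)\,e^{i\g\varphi_k^{ij}},
\end{equation}
where $\varphi_k^{ij}=-\frac12\big(k\wedge(b_i+b_j)+b_i\wedge b_j\big)\in\Q$. For $y\in\R^2$ we put
\[
B_y=\sum_ke^{k\cdot y}B_kW_k,\qquad\text{so that}\quad (B_y)^*=(B^*)_{-y}.
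\]

The trace of the coefficient of $W_0$ extends to a faithful trace $\tau$ on the $C^*$-algebra generated by the polynomial operators. The density of states $\mu$ is defined by $\tau(f(H))=\int f\,d\mu$, and its support is $\sigma(H)$. For $B$ invertible and $z\in\C$ let
\[
\cL(B)=\tfrac12\tau(\log BB^*),\qquad L(z)=\int\log|\lambda-z|\,d\mu(\lambda).
\]
Thus $\cL$ is the logarithm of the Fuglede--Kadison determinant, and $L(z)=\cL(H-z)$ for $z\notin\R$. The differential of $\cL$ at $B$ is $X\mapsto\Re\tau(XB^{-1})$. In particular $\cL$ is pluriharmonic along holomorphic families. For small $c>0$,
\begin{equation}\label{series}
B^{-1}=cB^*\sum_{j\ge0}(1-cBB^*)^j,\qquad 2\cL(B)=-n\log c-\sum_{j\ge1}\frac1j\,\tau\big((1-cBB^*)^j\big).
\end{equation}
The norm of a polynomial operator is a continuous function of $\g$ and of its coefficients \cite{Rie89}. Hence invertibility is an open condition on these parameters, the inverse is locally uniformly bounded, and $\tau(XB^{-1})$ and $\cL(B)$ are continuous by (\ref{series}).

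Let $\g=2\pi p/q$; fractions are always irreducible. Let $J_{p,q}={\rm diag}(e^{ij\g})$ and let $K_q$ be the cyclic shift of $\C^q$, so that $K_qJ_{p,q}=e^{i\g}J_{p,q}K_q$. The Floquet matrices of $B$ are
\[
B(\zeta)=\sum_k\zeta^k\,B_k\otimes w_k,\qquad w_k=e^{i\frac\g2k_1k_2}J_{p,q}^{k_1}K_q^{k_2}.
\]
Conjugation by $w_l$ multiplies $w_k$ by $e^{i\g k\wedge l}$. It follows, as in \cite{BS82}, that $\det B(\zeta)$ is a Laurent polynomial in
\[
Z=(\zeta_1^q,\zeta_2^q),
\]
with exponents bounded independently of $q$. Let $T_y$ be the torus $|\zeta_j|=e^{y_j}$, and $\langle\cdot\rangle_y$ the mean over $T_y$. Then $B_y$ is the direct integral of the matrices $B(\zeta)$, $\zeta\in T_y$, up to multiplicity. When it is invertible,
\begin{equation}\label{floq}
\tau(X_yB_y^{-1})=\frac1q\big\langle\Tr X(\zeta)B(\zeta)^{-1}\big\rangle_y,\qquad \cL(B_y)=\frac1q\big\langle\log|\det B(\zeta)|\big\rangle_y .
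\end{equation}

\begin{lemma}\label{lemorder}
Let $\g\in\R$. When $B_y$ is invertible, call \emph{order} of $B_y$ the vector $\nu=\nabla_y\cL(B_y)$. It belongs to a finite subset of $\Z^2$ depending only on $n$ and on the range of $B$, and it is locally constant in $(\g,B,y)$. If $B_{y'}$ is also invertible, then
\begin{equation}\label{convex}
\cL(B_{y'})\ge\cL(B_y)+\nu\cdot(y'-y).
\end{equation}
\end{lemma}

\begin{proof}
At rational flux, (\ref{floq}) shows that $\nu_j$ is the winding number of $\det B(\zeta)$ in the variable $Z_j$. It is a bounded integer. The last mean in (\ref{floq}) is a convex function of $y\in\R^2$, because $\log|\det B(\zeta)|$ is plurisubharmonic. This gives (\ref{convex}). Since $\nu=\Re\tau(B_y^{-1}\nabla_yB_y)$ and $\cL(B_y)$ are continuous in all parameters, the general case follows by approximation.
\end{proof}

\subsection{Invertibility at irrational flux}

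We use the following consequence of Theorems 1.2 and 1.3 of Avila, Jitomirskaya and Sadel \cite{AJS14}. \emph{Let $\g/2\pi$ be irrational and let $A:\R/2\pi\Z\to GL_d(\C)$ be analytic. For every small $\eta\ne0$, each gap between two consecutive Lyapunov exponents of the cocycle $A(\cdot+i\eta)$ over $x\mapsto x+\g$ corresponds to a dominated, in particular continuous, invariant splitting.}

\begin{lemma}\label{lemdense}
If the flux is irrational and $E\in\R$ is not an eigenvalue of $H$, then $H_y-E$ is invertible for a dense set of $y\in\R^2$.
\end{lemma}

\begin{proof}
Write $w=W_{(1,0)}$ and $S=W_{(0,1)}$. Let $\mathcal R$ be the ring of Laurent polynomials in $S$ with coefficients in $\C(w)$, with the rule $Sf(w)=f(e^{i\g}w)S$. It has left and right Euclidean division. By row and column operations we get
\[
H-E=X\,{\rm diag}(D_1,\dots,D_n)\,Y,\qquad X,Y\in GL_n(\mathcal R).
\]
No $D_i$ is zero. Otherwise $H-E$ would annihilate a non zero column over $\mathcal R$. Multiplying it on the right by a polynomial in $w$ to clear denominators, and applying it to $\delta_0$, we would obtain an eigenfunction with finite support.

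For $y_1$ outside a finite set, the coefficients of $X^{\pm1}$, $Y^{\pm1}$ and $D_i$ have no pole on the circle $|w|=e^{y_1}$, and the two extreme coefficients of each $D_i$ have no zero there. It is then enough to invert the operators $D_{i,y}$ obtained by the substitution $(w,S)\mapsto(e^{y_1}w,e^{y_2}S)$. After a change of gauge and a partial Fourier transform, $w$ and $S$ act on $\int^\oplus\ell^2(\Z)\,dx$ as multiplication by $e^{i(x+j\g)}$ and as the shift in $j$.

If $D_i$ has a single term there is nothing to prove. Otherwise the equation $D_iu=0$ defines an analytic invertible companion matrix $A_i(x-iy_1)$. For a dense set of $y_1$, the result quoted above applies to all the $A_i$. Take $y_2$ different from their Lyapunov exponents. Then $e^{-y_2}A_i(\cdot-iy_1)$ preserves a continuous splitting, possibly trivial, into a part with negative exponents and a part with positive exponents. By unique ergodicity the contraction and the expansion are uniform. The Green function of this exponential dichotomy gives a bounded inverse of $D_{i,y}$.
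\end{proof}

\subsection{Critical energies}

If $H_y-z$ is invertible with order $\nu$, we put
\[
c_y(z)=\cL(H_y-z)-\nu\cdot y .
\]
This function is harmonic in $z$. By (\ref{convex}), two points $y$ with the same order give the same value $c_y(z)$. For real $E$, taking adjoints shows that $H_{-y}-E$ has order $-\nu$ and that $c_{-y}(E)=c_y(E)$.

For $z\notin\R$ the order of $H-z$ is $0$, as one sees by moving $z$ to infinity. Applying (\ref{convex}) between $0$ and $y$ in both directions gives
\begin{equation}\label{sandwich}
c_y(z)\le L(z)\le c_y(z)+\nu\cdot y .
\end{equation}
By monotone convergence this also holds for real $z$, as long as $H_y-z$ is invertible. No condition on the flux is needed here.

\begin{definition}
For $E\in\R$, let $\cK(E)$ be the set of the orders of the invertible operators $H_y-E$ such that $c_y(E)=L(E)$. We say that $E$ is \emph{critical} if $\cK(E)$ contains two linearly independent vectors.
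\end{definition}

Every element of $\cK(E)$ is attained at some $y\in\Q^2$.

\begin{proposition}\label{propK}
Let the flux be irrational, and suppose that $E\in\sigma(H)$ is not an eigenvalue. Then $L$ is continuous at $E$, the set $\cK(E)$ is not empty, and $0\notin\cK(E)$. Under Hypothesis \ref{hyprot}, $E$ is critical.
\end{proposition}

\begin{proof}
By Lemmas \ref{lemorder} and \ref{lemdense} there is a sequence $y\to0$ along which $H_y-E$ is invertible with a fixed order $\nu$. The value $c_y(E)$ is constant along it. So (\ref{sandwich}) gives $c_y(E)=L(E)$, and also the continuity of $L$ at $E$. If an order were $0$, then $L$ would be harmonic near $E$ by (\ref{sandwich}), and $E$ would be outside the support of $\mu$.

Up to conjugation by the constant matrix ${\rm diag}(e^{b_i\cdot y})$, which does not change $\cL$, the operator $H_y$ is obtained from (\ref{defH}) by inserting the factor $e^{(x-x')\cdot y}$. Under Hypothesis \ref{hyprot}, conjugation by $u\mapsto u\circ\kappa$ changes $y$ into ${}^t\kappa y$ and preserves $\tau$. Hence $\cK(E)$ is invariant by $\kappa$. Since $\kappa$ has no real eigenvector, $E$ is critical.
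\end{proof}

\section{Two identities}\label{identities}

If $H_y-E$ and $H_{y'}-E$ are invertible, with $E$ real, and $X$ is a polynomial operator, we put
\[
g_y(X,E)=\tau\big(X_y(H_y-E)^{-1}\big),\qquad \Delta(X,E)=(g_y+g_{-y}-g_{y'}-g_{-y'})(X,E).
\]
The next statement plays the role of the reflectionless identity of Kotani theory \cite{KS88}. Its proof does not use transfer matrices.

\begin{proposition}\label{propcorner}
Suppose that $c_y(E)=c_{y'}(E)=L(E)$, and that $L(E+i\eta)-L(E)=O(\eta)$ as $\eta\downarrow0$. Then $\Delta(X,E)=0$ for all $X$.
\end{proposition}

\begin{proof}
By linearity we may take $X=X^*$ and $\|X\|\le1/2$. For $(z,\beta)\in\C^2$ close to $(E,0)$ let $B=H-z+\beta X$, and define $c_y(z,\beta)=\cL(B_y)-\nu\cdot y$ and $c_{y'}(z,\beta)$ as before. The function $\phi=\frac12(c_y-c_{y'})$ is pluriharmonic near $(E,0)$ and vanishes at this point. In the wedge $\Im z>|\Im\beta|/2$ the operator $B$ is invertible, so that
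\[
u(z,\beta)=\cL(B)-\tfrac12(c_y+c_{y'})(z,\beta)
\]
is pluriharmonic there. By (\ref{convex}), $\cL(B)\ge\max(c_y,c_{y'})$, that is, $u\ge|\phi|$. Our assumptions give $u(E+i\eta,0)=O(\eta)$.

Fix $b\in\{0,1\}$ and put $f(s)=u(E+s,bs)$. This function is harmonic in a small half disc $|s|<\rho$, $\Im s>0$. Harnack's inequality for $\beta\mapsto u(E+i\eta,\beta)$ in the disc $|\beta|<2\eta$ gives
\begin{equation}\label{Oeta}
f(i\eta)\le3\,u(E+i\eta,0)=O(\eta).
\end{equation}
Suppose that the derivative at $0$ of $\R\ni s\mapsto\phi(E+s,bs)$ is not zero. For small $\rho$ we then have $f(s)\ge c|\Re s|-C\Im s$. The harmonic function
\[
h(s)=\Im s\,\log\frac1{|s|}+\Re s\,\Big(\frac\pi2-\arg s\Big)=-\Im\big(s\log(s/i)\big)
\]
is at most $\frac\pi2|\Re s|+C\Im s$ on the boundary of the half disc. By the minimum principle, $f\ge\frac{2c}\pi h-C\Im s$ inside. Hence $f(i\eta)\ge\frac{2c}\pi\eta\log(1/\eta)-C\eta$, which contradicts (\ref{Oeta}).

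So this derivative vanishes for $b=0$ and for $b=1$. Therefore the derivative of $\phi$ with respect to real $\beta$ vanishes at $(E,0)$, which means that $\Re g_y(X,E)=\Re g_{y'}(X,E)$. Finally $\overline{g_y(X,E)}=g_{-y}(X,E)$.
\end{proof}

Let $y,y'\in\Q^2$ and let $I$ be a compact interval with distinct rational endpoints. We introduce two countable families of sets of fluxes.
\begin{itemize}
\item $S_1(y,y',I)$ is the set of $\g\in\R$ such that, for all $E\in I$, the operators $H_y-E$ and $H_{y'}-E$ are invertible, their orders are linearly independent, and $\Delta(X,E)=0$ for all $X$.
\item $S_2(y,I)$ is the set of $\g\in\R$ such that, for all $E\in I$, the operator $H_y-E$ is invertible, its order is not zero, and $L(E)=c_y(E)$.
\end{itemize}

\begin{proposition}\label{propS}
Let the flux $\g$ be irrational.

(i) If the set of critical energies is not a null set, then $\g$ belongs to some $S_1(y,y',I)$. Under Hypothesis \ref{hyprot}, this happens as soon as $\sigma(H)$ has positive measure.

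(ii) If $H$ has no eigenvalue and $\sigma(H)$ contains an interval, then $\g$ belongs to some $S_2(y,I)$.
\end{proposition}

\begin{proof}
(i) The derivative $\partial_\eta L(E+i\eta)$ is $\pi$ times the Poisson integral of $\mu$, so it is bounded for almost every $E$. Hence there is a pair of rational points $y,y'$ for which Proposition \ref{propcorner} applies, with independent orders, on an uncountable set of energies. Choose a point of this set which is not isolated in it, and a small interval $I$ around this point. Since $\Delta(X,\cdot)$ is analytic on $I$, it vanishes there. The second assertion follows from Proposition \ref{propK}, because the set of eigenvalues is countable.

(ii) By Proposition \ref{propK}, $L$ is continuous, and $\sigma(H)$ is covered by the closed sets $\{E\in I;\ L(E)=c_y(E)\}$, where $(y,I)$ runs over the countably many pairs such that $H_y-E$ is invertible with non zero order on $I$. By Baire's theorem one of these sets contains an interval.
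\end{proof}

\section{Dependence on the flux}\label{flux}

Traces of smooth functions of $H$ are well known to depend smoothly on the field. We need a quantitative form of this fact.

\begin{lemma}\label{lemflat}
Let $0<\vartheta\le1$, $A\ge1$, and let $J$ be a compact interval in the interior of an interval $\tilde J$. For $j\ge1$, let $F_j$ be a finite linear combination of exponentials $e^{i\omega\g}$, with $\omega$ real and $|\omega|\le Aj^2$, such that
\[
|F_j|\le A\ \text{ on }\R,\qquad|F_j|\le Ae^{-j^\vartheta/A}\ \text{ on }\tilde J .
\]
If the zeros of $F=\sum F_j$ accumulate at $\g_0\in J$, then
\[
|F(\g)|\le C\exp\big(-c|\g-\g_0|^{-\vartheta/(2-\vartheta)}\big),\qquad\g\in J,
\]
where $C$ and $c$ depend only on $\vartheta$, $A$, $J$ and $\tilde J$.
\end{lemma}

\begin{proof}
By the Phragm\'en--Lindel\"of principle, $\log|F_j/A|-Aj^2|\Im\g|$ is non positive. It is subharmonic in each half plane. There is $\rho>0$ such that $\tilde J$ has harmonic measure at least $1/2$ from every point within distance $\rho$ of $J$. At these points
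\[
|F_j(\g)|\le A\exp\big(Aj^2|\Im\g|-j^\vartheta/2A\big).
\]
Cauchy's inequality with radius $\min(\rho,N/j^2)$ gives, on $J$ and for $N\ge1$,
\[
\frac{|F^{(N)}|}{N!}\le Ae^{AN}\sum_je^{-j^\vartheta/2A}\max\Big(\frac1\rho,\frac{j^2}N\Big)^N\le C^{N+1}N^{(2/\vartheta-1)N}.
\]
All derivatives of $F$ vanish at $\g_0$. By Taylor's formula, $|F(\g)|\le C\big(CN^{2/\vartheta-1}|\g-\g_0|\big)^N$. We take for $N$ the integer part of a small multiple of $|\g-\g_0|^{-\vartheta/(2-\vartheta)}$.
\end{proof}

\begin{proposition}\label{propflat}
(i) Every point of $S_1=S_1(y,y',I)$ is interior to a compact interval $J$ with the following property. For every accumulation point $\g_0\in J$ of $S_1$, and for all $\g\in J$, $E\in I$, $x\in M_n(\C)$ and $m\in\Z^2$, we have at flux $\g$
\[
|\Delta(xW_m,E)|\le C\|x\|\,e^{C|m|}\exp\big(-c/|\g-\g_0|\big),
\]
with constants independent of these data.

(ii) Let $\g_0$ be a non isolated point of $S_2(y,I)$, and let $I'$ be the middle third of $I$. For $\g$ close to $\g_0$ we have at flux $\g$
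\[
0\le\int_{I'}\big(L(E)-c_y(E)\big)\,dE\le C\exp\big(-c|\g-\g_0|^{-2/3}\big).
\]
\end{proposition}

\begin{proof}
(i) Choose an interval $\tilde J$ around the given point on which the four inverses are uniformly bounded for $E\in I$. Let $B=H_y-E$. In (\ref{series}) take $c$ so small that $0\le1-cBB^*\le1$ for all real $\g$. Then
\[
g_y(xW_m,E)=e^{m\cdot y}\sum_{j\ge1}c\,\tau\big(xW_mB^*(1-cBB^*)^{j-1}\big).
\]
The $j$-th term is $O(\|x\|)$ on $\R$, and exponentially small in $j$ on $\tilde J$. A product $W_mW_{k^1}\cdots W_{k^r}$ has trace zero unless $m=-\sum k^i$, and in that case it equals $\exp(-i\frac\g2\sum_{i<i'}k^i\wedge k^{i'})$. In view of (\ref{Hpol}), the frequencies in $\g$ of the $j$-th term are therefore $O(j^2)$, uniformly in $m$. The same holds for $-y$ and $\pm y'$. We apply Lemma \ref{lemflat} with $\vartheta=1$.

(ii) By (\ref{sandwich}), $L-c_y\ge0$ on $I$ for all $\g$ near $\g_0$. Let $\chi\ge0$ be of Gevrey class $5/4$, supported in $I$ and equal to $1$ on $I'$. Put $f=\chi*\log|\cdot|$. Then
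\[
F(\g)=\int\chi\,(L-c_y)\,dE=\tau(f(H))-\int\chi\,c_y\,dE
\]
vanishes on $S_2(y,I)$. The last integral is expanded by the second series of (\ref{series}), as in (i). Let $R\ge\|H\|$ for all $\g$. The function $f(R\cos\theta)$ is of Gevrey class $5/4$, so the coefficients of the expansion of $f$ in Chebyshev polynomials on $[-R,R]$ are $O(\exp(-cj^{4/5}))$. The trace of the $j$-th Chebyshev polynomial of $H/R$ is bounded by $n$, and its frequencies are $O(j^2)$. We apply Lemma \ref{lemflat} with $\vartheta=4/5$.
\end{proof}

\section{Rational values of the flux}\label{rational}

From now on we consider families indexed by rational fluxes $\g=2\pi p/q$, and the symbols $O(\cdot)$ are uniform in $p$ and $q$. Put
\[
P(Z,E)=\det\big(E-H(\zeta)\big)=\sum_kP_k(E)Z^k,\qquad Q_X(Z,E)=\Tr\big(X(\zeta)\adj(E-H(\zeta))\big),
\]
where $\adj$ is the adjugate matrix. As $Q_X$ is a derivative of a determinant, it depends only on $(Z,E)$.

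An element of $\C[Z_1^{\pm1},Z_2^{\pm1},E]$ is called \emph{moderate} if its exponents in $Z$ are $O(1)$, its degree in $E$ is $O(q)$, and its coefficients are bounded by $e^{O(q)}$. By Cauchy's inequalities, $P$ is moderate.

\begin{definition}
We denote by $\cI$ the set of sums $\sum_{j=0}^{O(q)}E^jQ_{X_j}$, where each $X_j$ is a combination of the $W_m$, $|m|=O(q)$, with coefficients bounded by $e^{O(q)}$.
\end{definition}

Since $W_{qk}(\zeta)=\pm Z^k$, the set $\cI$ is stable by multiplication by moderate polynomials. It contains $P$, $\partial_EP$ and $Z_j\partial_{Z_j}P$: take for $X$ a multiple of $E-H$, of $1$, or of $\sum_k k_ja_kW_k$. It is a quantitative version of the ideal which defines the points where $E-H(\zeta)$ has a kernel of dimension at least two. More precisely, for $Q\in\cI$, $\zeta\in T_0$ and $E$ in a bounded subset of $\C$,
\begin{equation}\label{adjbound}
|Q(Z,E)|\le e^{O(q)}\,\|\adj(E-H(\zeta))\| .
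\end{equation}

\begin{proposition}\label{propsmall}
In Proposition \ref{propflat} (i), the interval $J$ can be chosen so that the following holds. Let $r\in\cI$ be a polynomial in $E$ alone. If $\g=2\pi p/q\in J$ and $q$ is large, all the coefficients of $r$ are bounded by $\exp\big(Cq-c/|\g-\g_0|\big)$, uniformly in $\g_0$.
\end{proposition}

\begin{proof}
We take $J$ and $\rho>0$ so small that $(H_{y''}-E)^{-1}$ is uniformly bounded for $\g\in J$, $E\in I$ and $y''$ within $\rho$ of one of the points $\pm y,\pm y'$. The four orders $\pm\nu,\pm\nu'$ are distinct.

Consider $h=\log(Z^{-\nu}P)$ as a function of $\log Z$. It is holomorphic and periodic in the tube of radius $\rho q$ around $qy$, because $\nu$ gives the winding numbers of $P$. Its real part is $O(q)$ there, by the bounds on $E-H(\zeta)$ and on its inverse. Hence its gradient is $O(1)$ in the tube of radius $\rho q/2$, and its oscillation on each torus of this tube is $O(1)$. Shifting the contour in its Fourier coefficients, we find that $h$ is constant on $T_y$ up to $O(e^{-cq})$. So $P$ is a constant multiple of $Z^\nu(1+o(1))$ on $T_y$, and for each $k$
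\[
P_k(E)Z^k/P=\delta_{k\nu}+o(1)\quad\text{on }T_y .
\]
The same holds on the three other tori, with their own orders. Therefore the linear form
\[
\Lambda(Q)=\langle Q/P\rangle_y+\langle Q/P\rangle_{-y}-\langle Q/P\rangle_{y'}-\langle Q/P\rangle_{-y'}
\]
satisfies $\Lambda(rP_\nu Z^\nu)=r(E)(1+o(1))$, uniformly for $E\in I$.

On the other hand $rP_\nu Z^\nu\in\cI$, and $\Lambda(Q_X)=-q\,\Delta(X,E)$ by (\ref{floq}). Proposition \ref{propflat} (i) gives $\sup_I|r|\le\exp(Cq-c/|\g-\g_0|)$. Finally, the coefficients of a polynomial of degree $O(q)$ are at most $e^{O(q)}$ times its supremum on the fixed interval $I$.
\end{proof}

\section{Lattices with one point per cell}\label{scalar}

We assume Hypothesis \ref{hyp2d} in this section. The convex hull $\cN$ of $\{k;\ a_k\ne0\}$ is then the unit ball of a norm $\|k\|=\max_e\ell_e(k)$. Here $e$ runs over the edges of $\cN$, and $\ell_e$ is the linear form equal to $1$ on $e$. Let $M$ be a positive integer such that all the forms $M\ell_e$ have integer coefficients.

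We first recall that \emph{$H$ has no eigenvalue}, by a standard argument (compare \cite{Shu94}). The equation $Hu=Eu$ can be solved for the term corresponding to a vertex of $\cN$. Thus the restriction of $u$ to a square of side $R$ is determined by $O(R)$ values near its boundary. The projection on $\ker(H-E)$ commutes with the magnetic translations, so its diagonal is a constant $\delta$. Taking the trace over the square gives $\delta R^2=O(R)$. So $\delta=0$, and the projection vanishes. In particular $\sigma(H)$ has no isolated point.

\subsection{Choice of the approximants}

Let $v$ be an endpoint of an edge $e$, and let $v,v+u,\dots,v+mu$ be the lattice points of $e$. The polynomial
\[
f_{v,e}(w)=\sum_{i=0}^ma_{v+iu}\,w^i
\]
has degree $m$ and does not vanish at $0$. Let $\mathcal E\subset\C^*\setminus\{1\}$ be the finite set of all quotients of two distinct roots of one of these polynomials. We say that $q$ is \emph{admissible} if it is prime to $M$ and if $|\rho^q-1|\ge q^{-2}$ for all $\rho\in\mathcal E$.

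\begin{lemma}\label{lemapprox}
For every irrational $\alpha$ there are infinitely many fractions $p/q$ with $q$ admissible and $|\alpha-p/q|\le Cq^{-2}$.
\end{lemma}

\begin{proof}
Let $s$ be the cardinality of $\mathcal E$ and $M'=s!\,M$. Take consecutive convergents $p'/q'$ and $p''/q''$ of $\alpha$, with $q'<q''$ large. Since $q'$ and $q''$ are coprime, there is $j\in[0,M')$ such that $q''+jq'$ is prime to $M'$. For $0\le i\le s$ put
\[
(p_i,q_i)=(p'',q'')+(j+iM')(p',q').
\]
These fractions are irreducible, because $p_iq'-q_ip'=\pm1$. They satisfy $q''\le q_i\le Cq''$ and $|q_i\alpha-p_i|\le C/q''$. The $q_i$ are prime to $M'q'$, and hence pairwise coprime.

Suppose that some $\rho\in\mathcal E$ satisfies $|\rho^{q_i}-1|<q_i^{-2}$ for two indices $i$. A B\'ezout relation with coefficients $O(q'')$ then gives $|\rho-1|\le C/q''$, which is false for large $q''$. So each $\rho$ excludes at most one of the $s+1$ indices.
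\end{proof}

\subsection{Elimination}

\begin{proposition}\label{propelim}
For large admissible $q$, the set $\cI$ contains

(i) a monic polynomial $r(E)$ of degree $O(q)$;

(ii) a polynomial $s(Z_1,E)$ which is monic and of bounded degree in $Z_1$.
\end{proposition}

\begin{proof}
\textit{(Step 1)} We give weights to monomials by
\[
\wt(Z^kE^j)=q\|k\|+j,\qquad\wt_e(Z^kE^j)=q\,\ell_e(k)+j .
\]
Each $\wt_e$ is additive, and $\wt=\max_e\wt_e$ is subadditive, with values in $M^{-1}\Z$. For a vertex $v$ of $\cN$ write $Q_v=Q_{W_v}=-\partial P/\partial a_v$, the coefficients $a_k$ being treated as independent variables.

Expanding the determinant shows that all monomials of $P$ and $Q_v$ have weight at most $q$. Since $q$ is prime to $M$, the only monomials of weight exactly $q$ are $E^q$ and the $Z^k$ with $k\in\partial\cN$. Consequently
\begin{equation}\label{R0}
R_0:=q^{-1}\partial_EP=E^{q-1}+\text{terms of smaller weight}.
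\end{equation}
The polynomials $F=P-ER_0$ and $Q_v$ belong to $\cI$ and do not contain $E^q$.

\textit{(Step 2)} Let $e$ be an edge with endpoint $v$, and write $f=f_{v,e}$. The parts of $F$ and $Q_v$ on which $\wt_e=q$ are of the form $Z^v\phi(Z^u)$ and $Z^v\psi(Z^u)$. Here $\phi$ and $\psi$ are polynomials of degree at most $m$, independent of $E$. These parts are $\det(-H_e(\zeta))$ and minus its derivative with respect to $a_v$, where
\[
H_e=\sum_{k\in e}a_kW_k=W_v\,f\big(e^{i\frac\g2v\wedge u}W_u\big).
\]
Put $\omega=e^{2i\pi/q}$. As $u$ is primitive, the spectrum of the unitary matrix $w_u$ is invariant by multiplication by $\omega$. So it consists of $q$ simple eigenvalues with ratios $\omega^j$. Thus, with $w$ a unimodular multiple of $\zeta^u$,
\[
|\phi(Z^u)|=\Big|\prod_{j=0}^{q-1}f(\omega^jw)\Big|,\qquad|\psi(Z^u)|=\Big|\sum_{j=0}^{q-1}\prod_{j'\ne j}f(\omega^{j'}w)\Big| .
\]
In particular $\phi$ has degree $m$, and its leading coefficient has modulus $|a_{v+mu}|^q$. Let $z_1,\dots,z_m$ be the roots of $f$, with multiplicity. At a root of $\phi$ we may take $w=z_i$ for some $i$, and then
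\[
|\psi|=|a_{v+mu}|^{q-1}\prod_{l=1}^m\ \prod_{j=1}^{q-1}|z_l-\omega^jz_i| .
\]
The inner product is $q|z_i|^{q-1}$ if $z_l=z_i$, and $|z_l^q-z_i^q|/|z_l-z_i|$ otherwise. Since $q$ is admissible, it is at least $e^{-Cq}$ in both cases. So the resultant of $\phi$ and $\psi$ is at least $e^{-Cq}$ in modulus. By Cramer's rule there are polynomials $A,B$ of degree less than $m$, with coefficients bounded by $e^{O(q)}$, such that $A\phi+B\psi=1$.

\textit{(Step 3)} Let $e'$ be the other edge at $v$, so that $\ell_e(u)=0$ and $\ell_{e'}(u)<0$. All monomials of
\[
\Theta_e=1-Z^{-v}\big(A(Z^u)F+B(Z^u)Q_v\big)
\]
satisfy $\wt_e<0$ and $\wt_{e'}\le0$. Define $\Theta_{e'}$ by exchanging the two edges. Then $1-\Theta_e\Theta_{e'}\in\cI$, and both weights are negative on the monomials of $\Theta_e\Theta_{e'}$. The exponents $k$ of these monomials are bounded. So there is a positive integer $d$, independent of $q$ and $v$, such that $\|dv+k\|=d+\max(\ell_e(k),\ell_{e'}(k))$ for all of them. We obtain a moderate element of $\cI$:
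\begin{equation}\label{Rv}
R_v:=Z^{dv}(1-\Theta_e\Theta_{e'})=Z^{dv}+\text{terms of smaller weight}.
\end{equation}

\textit{(Step 4)} Every $k$ is a combination of two adjacent vertices with non negative coefficients of sum $\|k\|$. Hence, if $\|k\|\ge2d$, there is a vertex $v$ with $\|k-dv\|=\|k\|-d$.

Let $D=(2d+1)q$. A monomial $Z^kE^j$ of weight in $[D,D+1)$ has $j\ge q-1$ or $\|k\|\ge2d$. Subtracting a monomial multiple of (\ref{R0}) or (\ref{Rv}), we replace it by a moderate combination of monomials whose weight is smaller by at least $1/M$. After at most $M$ rounds, all weights are less than $D$.

For $\|k\|<2d+1$, let $n_k$ be the least integer such that $q\|k\|+n_k\ge D$. We have found moderate polynomials $c_{kl}(E)$, of degree less than $n_l$, such that
\[
E^{n_k}Z^k-\sum_{\|l\|<2d+1}c_{kl}(E)Z^l\in\cI .
\]
The matrix $\big(E^{n_k}\delta_{kl}-c_{kl}(E)\big)$ has bounded size. Its determinant $r(E)$ is monic of degree $\sum n_k=O(q)$. Multiplying by the adjugate matrix gives $r(E)Z^0\in\cI$. This proves (i).

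For (ii), regard the polynomials in $E$ as coefficients. In (\ref{Rv}), the terms other than $Z^{dv}$ have exponents of norm less than $d$. A bounded number of reductions therefore gives moderate polynomials $c'_{kl}(E)$ such that
\[
Z_1Z^k-\sum_{\|l\|<2d}c'_{kl}(E)Z^l\in\cI,\qquad\|k\|<2d .
\]
We take $s=\det\big(Z_1\delta_{kl}-c'_{kl}(E)\big)$.
\end{proof}

\subsection{The Cantor structure}

\begin{proof}[\textbf{Proof of Theorem \ref{thCantor}}]
Since $H$ has no eigenvalue, it is enough by Proposition \ref{propS} (ii) to prove that each set $S_2(y,I)$ is countable. Suppose that one is not. Then it contains an irrational flux $\g_0$ which is not isolated in it. We let $\g=2\pi p/q$ run through the approximants of $\g_0$ given by Lemma \ref{lemapprox}. A quantity is called \emph{negligible} if it is $O(\exp(-cq^{4/3}))$ for some $c>0$. This property survives multiplication by $e^{O(q)}$ and extraction of roots of bounded order. The estimates below are uniform in $\theta_1$.

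\textit{(Step 1) The central Floquet multipliers are almost unimodular.} Let $\nu\ne0$ be the order of $H_y-E$. By (\ref{sandwich}), $\nu\cdot y''\ge0$ for all $y''$ near $y$, so $\nu\cdot y>0$. A change of basis in $SL_2(\Z)$ preserves the form (\ref{defH}) and Hypothesis \ref{hyp2d}. As $y$ is rational, we may thus assume that $y=(0,y_2)$ with $y_2>0$. Then $\nu_2>0$.

Write $\zeta=(e^{i\theta_1},e^{i\theta_2})$ and $H(\theta_1,\theta_2)=H(\zeta)$. For real $\theta_1$ and $E\in I$, the polynomial $Z_2\mapsto P(e^{iq\theta_1},Z_2,E)$ has $2\nu_2$ roots in the annulus $\big|\log|Z_2|\big|<qy_2$. Let $G(\theta_1,E)$ be the sum of $\big|\log|Z_2|\big|$ over these roots. Jensen's formula, (\ref{floq}) and $c_{-y}=c_y$ give
\[
q\big(L(E)-c_y(E)\big)=\frac1{4\pi}\int_0^{2\pi}G(\theta_1,E)\,d\theta_1 .
\]
By Proposition \ref{propflat} (ii), there is a set $\Omega\subset[0,2\pi]$ of measure at least $\pi$ such that
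\begin{equation}\label{Gneg}
\int_{I'}G(\theta_1,E)\,dE\quad\text{is negligible for }\theta_1\in\Omega .
\end{equation}

Let $C_0\ge1$ be a bound for $\|\partial_{\theta_2}H\|$ when $\theta_1$ is real and $|\Im\theta_2|\le y_2$. For fixed real $\theta_1$, the ordered eigenvalues $\lambda_j(\theta_2)$ of the hermitian matrix $H(\theta_1,\theta_2)$ are $C_0$-Lipschitz and $2\pi/q$-periodic. If $e^{iq(\theta_2+i\eta)}$ is a root in the annulus, with $\theta_2,\eta$ real, then $E$ is an eigenvalue of $H(\theta_1,\theta_2+i\eta)$. Hence
\begin{equation}\label{distG}
\min_j|E-\lambda_j(\theta_2)|\le C_0|\eta|\le C_0\,G(\theta_1,E).
\end{equation}

\textit{(Step 2) Choice of a band edge.} Let $r$ and $s$ be given by Proposition \ref{propelim}. The interval $I'$ contains at least $cq$ disjoint intervals of length $30C_0/q$. Choose one of them, $I''$, such that only $O(1)$ roots of $r$, counted with multiplicity, lie within distance $1/q$ of it.

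Fix $\theta_1\in\Omega$. By (\ref{Gneg}) and (\ref{distG}), some $\lambda_j$ takes a value at negligible distance from the middle third of $I''$. The range of $\lambda_j$ has length at most $2\pi C_0/q$. So its maximum $E'=\lambda_j(\theta_2')$ satisfies $[E',E'+1/q]\subset I''$.

\textit{(Step 3) This edge is almost a double eigenvalue.} Put
\[
d=\min\Big(1,\min_{i\ne j}|\lambda_i(\theta'_2)-E'|\Big).
\]
We claim that $d$ is negligible, and we may assume $d>0$. After multiplication by a fixed power of $Z_2$, the function $P(e^{iq\theta_1},\cdot,E)$ is a polynomial $\Pi$ of degree at most $N$, with $N$ independent of $q$. Let $\delta=e^{-C_1q}d^N$, where $C_1$ is a large constant, and let $E\in[E'+\delta/2,E'+\delta]$.

At $Z_2'=e^{iq\theta_2'}$ we have $|\Pi(Z'_2)|\le e^{Cq}\delta$. On the circle $|Z_2|=e^{qy_2}$ we have $|\Pi|\ge e^{-Cq}$, because $(H_y-E)^{-1}$ is uniformly bounded. If $\rho$ is the distance from $Z'_2$ to the roots of $\Pi$, factorization gives
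\[
\rho^N|\Pi(Z_2)|\le|\Pi(Z_2')|\,\big(\rho+|Z_2-Z_2'|\big)^N .
\]
For $C_1$ large enough, it follows that $\rho\le d\,e^{-q}$. So, for large $q$, there is a root $e^{iq(\theta_2+i\eta)}$ in the annulus with $|\theta_2-\theta_2'|\le d/4C_0$.

At this point $\theta_2$ we have $\lambda_j(\theta_2)\le E'\le E-\delta/2$. For $i\ne j$ we have $|\lambda_i(\theta_2)-E|\ge d-d/4-\delta\ge\delta/2$. By (\ref{distG}), $G(\theta_1,E)\ge\delta/2C_0$. Integrating in $E$ and using (\ref{Gneg}), we see that $\delta^2$ is negligible. This proves the claim.

\textit{(Step 4) Conclusion.} The hermitian matrix $H(\theta_1,\theta_2')$ has two eigenvalues at negligible distance from $E'$. Hence $\adj(z-H(\theta_1,\theta_2'))$ is negligible for every complex $z$ at negligible distance from $E'$. By (\ref{adjbound}), $r(E')$ is negligible.

The polynomial $r$ is monic, and its roots at distance more than $1/q$ from $I''$ contribute to $|r(E')|$ a factor at least $q^{-Cq}$. So $E'$ is at negligible distance from one of the $O(1)$ other roots, say $E_*$. By (\ref{adjbound}) again, $s(e^{iq\theta_1},E_*)$ is negligible.

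The polynomials $s(\cdot,E_*)$ are monic, of bounded degree and in bounded number, and their list does not depend on $\theta_1$. Thus, for all $\theta_1\in\Omega$, the point $e^{iq\theta_1}$ is at negligible distance from a set of $O(1)$ points. The measure of $\Omega$ is then negligible, whereas it is at least $\pi$. This contradiction proves the theorem.
\end{proof}

\subsection{The measure of the spectrum}

\begin{proof}[\textbf{Proof of Theorem \ref{thzero}}]
A non constant symbol invariant by $\kappa$ satisfies Hypothesis \ref{hyp2d}. Suppose that some $S_1(y,y',I)$ is uncountable. It then contains an irrational flux $\g_0$ which is not isolated in it. Along the approximants of Lemma \ref{lemapprox}, we apply Proposition \ref{propsmall} to the monic polynomial $r$ of Proposition \ref{propelim}. This gives
\[
1\le\exp(Cq-cq^2),
\]
which is false for large $q$. So all the sets $S_1(y,y',I)$ are countable. By Proposition \ref{propS} (i), $\sigma(H)$ has zero measure for all but countably many $\g$. Since $H$ has no eigenvalue, the spectrum is then a Cantor set and is purely singular continuous.
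\end{proof}

\begin{remark}
The symmetry serves only to make every energy of the spectrum critical. Under Hypothesis \ref{hyp2d} alone, the same proof shows that the critical energies form a null set for all but countably many $\g$.
\end{remark}

\section{Lattices with several points per cell}\label{multi}

For matrix symbols the edge operators are no longer weighted shifts, and Step 2 of Proposition \ref{propelim} fails. We replace it by an arithmetic argument. It uses a fact familiar for quantum algebras at roots of unity: modulo a prime $q$, the $q$-th roots of unity become $1$, so the magnetic field disappears.

\begin{proof}[\textbf{Proof of Theorem \ref{thmulti}}]
\textit{(Step 1) An element of $\cI$.} At any rational flux, the exponents of $P$ in $Z$ lie in $\cN$. Indeed, a term of the $nq\times nq$ determinant defines a $q$-regular bipartite multigraph on the $n$ block rows and $n$ block columns, and each of its edges $(i,j)$ carries an exponent in $A_{ij}$. By K\"onig's theorem this multigraph is a union of $q$ perfect matchings. So the total exponent of $\zeta$ lies in $q\cN$.

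For a Laurent polynomial $\Pi=\sum_{k\in\cN}\Pi_kZ^k$ and an integer $d\geq1$, consider the linear map
\[
(A_0,A_1,A_2)\longmapsto A_0\Pi+A_1Z_1\partial_{Z_1}\Pi+A_2Z_2\partial_{Z_2}\Pi
\]
from triples of polynomials with exponents in $d\cN$ to polynomials with exponents in $(d+1)\cN$. For $\Pi=P^0(\cdot,E_0)$, Condition B says that these three generators have no common zero on the projective toric surface of $\cN$. By the Nullstellensatz the map is onto for large $d$. Fix such a $d$, and a maximal minor $\Phi$ which does not vanish at $P^0(\cdot,E_0)$. It is a fixed polynomial in the $\Pi_k$ with integer coefficients. Put
\[
r^0(E)=\Phi\big(P^0(\cdot,E)\big),\qquad r(E)=\Phi\big(P(\cdot,E)\big).
\]
Then $r^0\ne0$. By Cramer's rule, $r$ is a combination of $P$ and the $Z_j\partial_{Z_j}P$ with moderate coefficients. So $r\in\cI$.

\textit{(Step 2) Reduction modulo $q$.} Multiplying $H$ by an integer, we may assume that the amplitudes lie in the ring of integers $\mathcal O$ of a number field. Let $\rho^0\in\mathcal O$ be a non zero coefficient of $r^0$, say that of $E^j$. Let $D$ be a positive even integer such that all the $D\varphi_k^{il}$ in (\ref{Hpol}) are integers. For a large prime $q$ and $p\notin q\Z$, put
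\[
\g_p=2\pi Dp/q,\qquad\omega=e^{2i\pi/q}.
\]
The entries of $H(\zeta)$ at flux $\g_p$ are obtained by setting $T=\omega^p$ in Laurent polynomials in $(T,\zeta)$ which have coefficients in $\mathcal O$ and do not depend on $p$. So the coefficient of $E^{qj}$ in $r$ is $\rho(\omega^p)$, for some $\rho\in\mathcal O[T^{\pm1}]$.

Let $\mathfrak q$ be a prime ideal of $\mathcal O[\omega]$ containing $q$. Modulo $\mathfrak q$ we have $\omega\equiv1$, so $H(\zeta)\equiv\sum_k\zeta^ka_k(0)\otimes K_q^{k_2}$. In characteristic $q$ the matrix $K_q$ is unipotent. Putting it in triangular form, we get $P\equiv P^0(\zeta,E)^q$. Thus each coefficient $P_k(E)$ is congruent to the $q$-th power of the corresponding coefficient of $P^0$. Since $\Phi$ has integer coefficients,
\[
r(E)\equiv r^0(E)^q,\qquad\rho(\omega^p)\equiv(\rho^0)^q\pmod{\mathfrak q}.
\]
If $q$ does not divide the norm of $\rho^0$, it follows that $\prod_{p=1}^{q-1}\rho(\omega^p)$ is a non zero element of $\mathcal O$. Its conjugates come from the same construction with conjugate amplitudes, so each is a product of $q-1$ factors bounded by $e^{O(q)}$. As its norm is a non zero integer, we obtain
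\begin{equation}\label{prodformula}
\prod_{p=1}^{q-1}|\rho(\omega^p)|\ge e^{-Cq^2},\qquad|\rho(\omega^p)|\le e^{Cq}.
\end{equation}

\textit{(Step 3) Conclusion.} By Proposition \ref{propS} (i), it is enough to prove that each set $S_1=S_1(y,y',I)$ has measure zero. This set is locally closed, hence measurable. Suppose that its measure is positive. Then there is an interval $J$ as in Proposition \ref{propsmall}, of length less than $1$, such that the set $S$ of the non isolated points of $S_1\cap J$ has measure $|S|>0$.

Fix $\varepsilon>0$, and let $\g$ be a density point of $S$. For all large $q$, the point of $(2\pi D/q)\Z$ closest to $\g$ lies within $\varepsilon/q$ of $S$. So, for large $q$, this holds for all $\g$ in a set of measure at least $|S|/2$. Hence at least $c_1q$ integers $p\notin q\Z$ satisfy $\g_p\in J$ and ${\rm dist}(\g_p,S)<\varepsilon/q$, where $c_1>0$ does not depend on $\varepsilon$. They are distinct modulo $q$. For each of them, Proposition \ref{propsmall} gives $|\rho(\omega^p)|\le\exp(Cq-cq/\varepsilon)$. Together with (\ref{prodformula}), this yields
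\[
e^{-Cq^2}\le\exp\big(Cq^2-c\,c_1q^2/\varepsilon\big),
\]
with constants independent of $\varepsilon$. This is false for small $\varepsilon$, and the theorem is proved.
\end{proof}

\end{document}
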